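\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Defn}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{defn}{\begin{Defn}\rm}{\end{Defn}}
\newenvironment{rem}{\begin{Remark}\rm}{\end{Remark}}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.}}%
{\nopagebreak\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1.}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\cg}{{\mathfrak g}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\Lip}{Lip}
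\DeclareMathOperator{\Evol}{Evol}
\DeclareMathOperator{\evol}{evol}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\GL}{GL}
\begin{document}
\begin{center}
{\Large\bf A characterization of the continuous inverse\\[3mm]
algebras with regular unit group}\vspace{4mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}\noindent
We show that the unit group of a continuous inverse algebra $A$ is a regular Lie group if and only if $A$ is Mackey-complete and the $n$-fold products in $A$ (equivalently, the $n$-fold commutators) grow at most like a power of $n!$. This growth condition is strictly weaker than the sufficient condition of Gl\"ockner and Neeb, yet it can fail in nuclear Fr\'echet algebras. We obtain nuclear Fr\'echet--Lie groups which are not regular, and even one without an exponential function.
\end{abstract}
{\footnotesize {\em Classification}: 22E65 (primary); 16N40, 34G10, 46G20, 46H05.}\\[6mm]
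{\bf Introduction and statement of the main results}\\[3mm]
By an \emph{algebra} we mean a unital associative algebra over $\K\in\{\R,\C\}$. A \emph{continuous inverse algebra} is a Hausdorff locally convex algebra $A$ with jointly continuous multiplication, open unit group $A^\times$ and continuous inversion. The group $A^\times$ is then a $\K$-analytic Lie group \cite{ALG}. In this article we determine exactly when it is regular in the sense of Milnor \cite{Mil}.

Let $G$ be a Lie group with a locally convex model space and Lie algebra~$\cg$. An \emph{evolution} of a continuous curve $\gamma\colon[0,1]\to\cg$ is a $C^1$-solution $\eta\colon[0,1]\to G$ of
\begin{equation}\label{ivp}
\eta'(t)=\eta(t)\gamma(t),\qquad \eta(0)=1.
\end{equation}
Evolutions are unique, and we write $\Evol(\gamma):=\eta$ and $\evol(\gamma):=\eta(1)$. Let $\cD\sub C^\infty([0,1],\cg)$ be the set of smooth curves having an evolution, with the induced topology. \emph{Regularity} of $G$ means that $\cD=C^\infty([0,1],\cg)$ and that $\evol\colon\cD\to G$ is smooth. It forces $\cg$ to be \emph{Mackey-complete}, that is, all Lipschitz curves in $\cg$ are Riemann integrable \cite[Proposition~6.3.2]{Book}. For $G=A^\times$ we have $\cg=A$, and the product in (\ref{ivp}) is that of~$A$.

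Our criterion involves the $n$-linear maps $\mu_n,\kappa_n\colon A^n\to A$ given by
\[
\mu_n(x_1,\ldots,x_n):=x_1\cdots x_n,\quad
\kappa_n(x_1,\ldots,x_n):=[x_1,[x_2,\ldots,[x_{n-1},x_n]\ldots]],
\]
where $\kappa_1(x):=x$. Let $P(A)$ be the set of continuous seminorms on $A$. For an $n$-linear map $\beta\colon A^n\to A$ and $p,q\in P(A)$, put
\[
\|\beta\|_{p,q}:=\sup\{p(\beta(x_1,\ldots,x_n))\colon q(x_1),\ldots,q(x_n)\leq 1\}\in[0,\infty].
\]
Gl\"ockner and Neeb \cite{GN} proved that $A^\times$ is regular if $A$ is Mackey-complete and satisfies:
\begin{itemize}
\item[($*$)] For each $p\in P(A)$ there are $q\in P(A)$ and $r>0$ with $\sum_{n} r^n\|\mu_n\|_{p,q}<\infty$.
\end{itemize}
We replace ($*$) with a condition which is also necessary.

\head{Theorem I}
\emph{Let $A$ be a real or complex continuous inverse algebra. Then $A^\times$ is regular if and only if $A$ is Mackey-complete and satisfies}:
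\begin{itemize}
\item[($\dagger$)] \emph{For each $p\in P(A)$ there are $q\in P(A)$ and $s\geq 0$ such that}
\[
\|\mu_n\|_{p,q}\leq n^{sn}\quad\mbox{\emph{for all} $n\in\N$.}
\]
\end{itemize}
\emph{Whether or not $A$ is Mackey-complete, $(\dagger)$ is equivalent to each of the following conditions}:
\begin{itemize}
\item[(a)] \emph{For each $p\in P(A)$ there are $q\in P(A)$ and $r>0$ such that}
\[
\sum_{n=1}^\infty\frac{r^n}{n!}\,\|\mu_n\|_{p,q}<\infty.
\]
\item[(b)] \emph{For each $p\in P(A)$ there are $q\in P(A)$ and $s\geq0$ such that $\|\kappa_n\|_{p,q}\leq n^{sn}$ for all $n\in\N$.}
\item[(c)] \emph{The map $\evol\colon\cD\to A^\times$ is continuous at $0$.}
\end{itemize}
Moreover, a regular unit group is automatically $C^0$-regular with analytic evolution map, and it is $L^1$-regular if $A$ is a Fr\'echet space (Proposition~\ref{stronger}). The last property was known for locally m-convex Fr\'echet algebras \cite[Proposition~7.15]{Meas}. Here \emph{locally m-convex} means that the topology can be defined by submultiplicative seminorms.

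\head{Remark A}
It is shown in \cite{GN} that locally m-convex algebras satisfy ($*$), and a classical argument (cf.\ \cite{MRZ}) gives the converse. Indeed, under ($*$) we can rescale $q$ so that $\|\mu_n\|_{p,q}\leq1$ for all $n$. The absolutely convex hull $U$ of all finite products of elements of $\{q\leq1\}$ is then a $0$-neighbourhood with $UU\sub U\sub\{p\leq1\}$. So the theorem of \cite{GN} applies only to locally m-convex algebras.

The factor $1/n!$ in (a) is the volume of a simplex, and is already present in the estimates of \cite{GN}. The new points are that continuity of $\evol$ for the $C^\infty$-topology implies ($\dagger$), and that ($\dagger$) improves itself. However large the exponents $s$ are, they can be traded for a change of seminorm, with the result that $\|\mu_n\|_{p,q}\leq(1+\log n)^n$ (Lemma~\ref{boot}).
\medskip

The Lie algebra $(A,[.,.])$ is called \emph{asymptotic estimate} if (b) holds with $s=0$ (see \cite{Ha1}).

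\head{Corollary}
\emph{Let $A$ be a Mackey-complete continuous inverse algebra.}
\begin{itemize}
\item[(i)] \emph{If the Lie algebra of $A$ is asymptotic estimate, then $A^\times$ is regular.}
\item[(ii)] \emph{If $A^\times$ is regular, then so are the groups $\GL_m(A)$ for $m\in\N$ and, if $\K=\R$, the group $(A_\C)^\times$.}
\end{itemize}
\begin{proof}
Part (i) is immediate from Theorem~I. The algebras $M_m(A)$ and $A_\C$ are Mackey-complete continuous inverse algebras (see \cite{ALG}), and both inherit ($\dagger$). For $M_m(A)$, use the seminorms $(x_{ij})\mapsto\sum_{i,j}p(x_{ij})$. For $A_\C$, use (\ref{cplx}) below.
\end{proof}

Our second result shows that ($\dagger$) is strictly weaker than ($*$) and is not automatic, even among nuclear Fr\'echet algebras.

\head{Theorem II}
\emph{Let $\K\in\{\R,\C\}$.}
\begin{itemize}
\item[(a)] \emph{There is a nuclear Fr\'echet continuous inverse algebra over $\K$ which violates $(*)$ and has a regular unit group.}
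\item[(b)] \emph{There is a nuclear Fr\'echet continuous inverse algebra $A$ over $\K$ whose unit group is not regular. In fact, there is a curve $\gamma$ in a two-dimensional subspace of $A$, given by an everywhere convergent power series, such that} (\ref{ivp}) \emph{has no $A$-valued $C^1$-solution on any interval $[0,\ve]$ with $\ve>0$.}
\item[(c)] \emph{There is a real Lie group, modelled on a nuclear Fr\'echet space, which has no exponential function.}
\end{itemize}

\head{Remark B}
Hanusch \cite[Theorem~2]{Ha1} generalized the theorem of \cite{GN} to Lie groups $G$ with asymptotic estimate Lie algebra. Such a group is regular if and only if $\cg$ is Mackey-complete and the group $G$ itself is locally $\mu$-convex and Mackey-complete, in the sense explained there. By the corollary, the two conditions on the group are redundant for unit groups. Theorem~I also covers regular groups whose Lie algebras are not asymptotic estimate (Remark~\ref{notAE}). A Fr\'echet--Lie group is regular as soon as all smooth curves have evolutions \cite[Corollary~D]{Ha2}. For a Fr\'echet continuous inverse algebra, ($\dagger$) is therefore equivalent to the mere existence of these evolutions.

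\head{Remark C}
Problems~II.1 and II.2 in \cite{Nee} ask whether a Mackey-complete model space guarantees an exponential function, or regularity. Han and Saluta \cite{HS} recently answered both in the negative. They give the unitization of a graded Golod nil algebra its finest locally convex topology, so that the model space $\C^{(\N)}$ is complete but not metrizable. They also show that, for finitely generated graded nil algebras topologized in this way, regularity, ($*$) and finite-dimensionality are equivalent. Their obstruction depends on bounded sets being finite-dimensional, which never holds in an infinite-dimensional Fr\'echet space. To our knowledge, Theorem~II provides the first counterexamples modelled on Fr\'echet spaces. The use of Golod--Shafarevich algebras for these problems is due to \cite{HS}, and so is the suspension which leads from (b) to (c). Curves made of short pulses, as in Lemma~\ref{nec}, also occur there.

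\head{Remark D}
Fr\'echet continuous inverse algebras which are not locally m-convex go back to \.{Z}elazko \cite{Zel}. Ours are weighted completions of a single graded algebra. It is built by Golod's method \cite{Gol}, but with exponentially many relations in each large degree. The relations are chosen to control the powers of infinite series, and not only those of polynomials.

\head{Remark E}
We do not know whether every continuous inverse algebra with a polynomial identity satisfies ($\dagger$), nor whether regularity implies $C^0$-regularity for arbitrary Lie groups.

\section{Notation and preparatory lemmas}\label{secone}
We collect our conventions and four known lemmas. The first is quoted from \cite{GN}, and short proofs of the others are given in Appendix~A.

\head{Basic notation}
We write $\N=\{1,2,\ldots\}$, $\N_0=\N\cup\{0\}$, and $\log$ for the natural logarithm. The function
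\[
\Lambda(t):=1+\log t
\]
is an increasing bijection of $[1,\infty[$ onto itself, with $\Lambda(t)\leq t$. Its $j$-th iterate is denoted by $\Lambda_j$, with $\Lambda_0(t)=t$. For an $n$-linear map $\beta$ with $\|\beta\|_{p,q}<\infty$ and $c>0$, we have
\[
p(\beta(x_1,\ldots,x_n))\leq\|\beta\|_{p,q}\,q(x_1)\cdots q(x_n),\qquad
\|\beta\|_{p,cq}=c^{-n}\|\beta\|_{p,q}.
\]
In a bound for $\|\mu_n\|_{p,q}$, factors $C$ or $C^n$ can thus be removed by rescaling~$q$.

If $A$ is real, then $p\in P(A)$ extends to the seminorm $p_\C(x+iy):=\sup_\theta p(x\cos\theta-y\sin\theta)$ on $A_\C$, which lies between $\max\{p(x),p(y)\}$ and $p(x)+p(y)$. Expanding a product of $n$ elements of $A_\C$ into $2^n$ terms gives
\begin{equation}\label{cplx}
\|(\mu_n)_\C\|_{p_\C,q_\C}\leq2^n\|\mu_n\|_{p,q}.
\end{equation}

\head{Analytic maps and function spaces}
Smooth and analytic maps are understood as in \cite[Section~1]{GN}. In particular, a map is real analytic if it has a complex analytic extension, and analytic maps are smooth. The topology of $C^k([0,1],E)$ is given by the seminorms $\|\gamma\|_{C^j,p}:=\max_{i\leq j}\max_tp(\gamma^{(i)}(t))$, for $p\in P(E)$ and finite $j\leq k$.

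If $E$ is a Fr\'echet space, then $L^1([0,1],E)$ is the Fr\'echet space of classes of Bochner integrable curves, with seminorms $\|\gamma\|_{L^1,p}:=\int_0^1p(\gamma(t))\,dt$. Their primitives form the Fr\'echet space $AC([0,1],E)\cong E\times L^1([0,1],E)$ of absolutely continuous curves (see \cite{Meas}).

\begin{la}[{\cite[Lemmas 1.1 and 1.4]{GN}}]\label{quoted}
\mbox{}
\begin{itemize}
\item[\rm(a)] Let $X$ and $Y$ be complex locally convex spaces, with $Y$ Mackey-complete, and let $f_n\colon X\to Y$ be continuous homogeneous polynomials of degree $n\in\N_0$. Suppose that $\sum_nf_n$ converges pointwise in the completion of $Y$ to a continuous map $f$. Then $f(X)\sub Y$, and $f\colon X\to Y$ is complex analytic.
\item[\rm(b)] If $E$ is Mackey-complete, then so is $C^1([0,1],E)$.
\end{itemize}
\end{la}

\head{Symmetrized products}
Put $\mu_m^{\sym}(x_1,\ldots,x_m):=\frac1{m!}\sum_\sigma x_{\sigma(1)}\cdots x_{\sigma(m)}$, the sum being taken over all permutations. The next lemma is contained in \cite[Remark~A]{GN}.

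\begin{la}\label{sym}
If $A$ is a continuous inverse algebra and $p\in P(A)$, then there is $u\in P(A)$ with $\|\mu_m^{\sym}\|_{p,u}\leq1$ for all $m\in\N$.
\end{la}
We also need an explicit form of the Poincar\'e--Birkhoff--Witt decomposition (cf.\ \cite{Sol} and \cite[Chapter~3]{Reu}), with a crude bound for its coefficients.

\begin{la}\label{pbw}
Let $x_1,\ldots,x_n$ be elements of an algebra. There are elements $z_B$, indexed by the non-empty sets $B\sub\{1,\ldots,n\}$, such that
\[
x_1\cdots x_n=\sum_{\{B_1,\ldots,B_m\}}\mu_m^{\sym}(z_{B_1},\ldots,z_{B_m}),
\]
where the sum runs over all partitions of $\{1,\ldots,n\}$. If $B$ has $k$ elements, then $z_B$ is a linear combination of the commutators $\kappa_k(x_{i_1},\ldots,x_{i_k})$ with $\{i_1,\ldots,i_k\}=B$, and the absolute values of the coefficients add up to at most $k^k$.
\end{la}

\head{Graded algebras}
Let $F=\bigoplus_{n\geq0}F_n$ be the free algebra over $\K$ on two letters $a,b$. Thus the words $w$ of length $|w|=n$ form a basis of $F_n$. We use the following case of the Golod--Shafarevich theorem \cite{GS}.

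\begin{la}\label{gs}
Let $I\sub F$ be an ideal generated by homogeneous elements of degree $\geq2$, at most $r_n$ of which have degree $n$. If $\sum_{n\geq2}r_n(2/3)^n\leq1/3$, then all homogeneous components of $F/I$ are non-zero.
\end{la}

\section{Growth of products and Picard iteration}\label{sectwo}
Throughout this section, $A$ is a Hausdorff locally convex algebra with jointly continuous multiplication which satisfies ($\dagger$). Inverses play no role yet.

\begin{la}[Self-improvement]\label{boot}
For all $p\in P(A)$ and $j\in\N_0$, there is $q\in P(A)$ such that $\|\mu_n\|_{p,q}\leq\Lambda_j(n)^n$ for all $n\in\N$.
\end{la}
\begin{proof}
We first prove the following statement by induction on $j$:
\begin{itemize}
\item[$(\dagger_j)$] For each $p\in P(A)$ there are $q\in P(A)$ and $t\geq0$ with $\|\mu_n\|_{p,q}\leq\Lambda_j(n)^{tn}$ for all $n\in\N$.
\end{itemize}
Statement $(\dagger_0)$ is ($\dagger$). Assume $(\dagger_j)$ and let $p\in P(A)$. Apply ($\dagger$) to $p$, and then $(\dagger_j)$ to the resulting seminorm $u$. This gives $u,q\in P(A)$ and $s,t\geq0$ with
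\[
\|\mu_m\|_{p,u}\leq m^{sm}\quad\mbox{and}\quad\|\mu_m\|_{u,q}\leq\Lambda_j(m)^{tm}\quad\mbox{for all $m\in\N$.}
\]
Given $n\in\N$, put $\ell:=\lfloor\Lambda(n)\rfloor$ and $m:=\lceil n/\ell\rceil$. Then $\log n<\ell\leq n$, whence $m\leq n$ and $m\leq2n/\ell$. It follows that $m\log m\leq2n$.

Let $x_1,\ldots,x_n\in A$ with $q(x_i)\leq1$. Write $x_1\cdots x_n=y_1\cdots y_m$, where $y_i$ is a product of $\ell_i$ consecutive factors, $1\leq\ell_i\leq\ell$ and $\sum_i\ell_i=n$. Then
\[
u(y_i)\leq\Lambda_j(\ell_i)^{t\ell_i}\leq\Lambda_{j+1}(n)^{t\ell_i},
\]
and therefore
\[
p(x_1\cdots x_n)\leq m^{sm}u(y_1)\cdots u(y_m)\leq e^{2sn}\Lambda_{j+1}(n)^{tn}.
\]
Replacing $q$ with $e^{2s}q$, we obtain $(\dagger_{j+1})$.

Finally, for each $t\geq0$ there is $C>0$ with $\Lambda(y)^t\leq Cy$ for all $y\geq1$. Hence $(\dagger_{j+1})$ yields $\|\mu_n\|_{p,q}\leq C^n\Lambda_j(n)^n$, and it remains to rescale $q$.
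\end{proof}

With this bound available, we can run the iteration of \cite[Section~2]{GN}.

\begin{numba}\label{cases}
We treat three situations at once:
\begin{itemize}
\item[(i)] $A$ is Mackey-complete, $X:=\Lip([0,1],A)$ is the space of Lipschitz curves with the topology induced by $C([0,1],A)$, and $Y:=C^1([0,1],A)$.
\item[(ii)] $A$ is sequentially complete, $X:=C([0,1],A)$ and $Y:=C^1([0,1],A)$.
\item[(iii)] $A$ is a Fr\'echet space, $X:=L^1([0,1],A)$ and $Y:=AC([0,1],A)$.
\end{itemize}
Let $\|.\|_p$ stand for $\|.\|_{C^0,p}$ in (i) and (ii), and for $\|.\|_{L^1,p}$ in (iii). In each case $Y$ is Mackey-complete (see Lemma~\ref{quoted}\,(b)), and its topology is defined by the seminorms $|\eta|_p:=p(\eta(0))+\|\eta'\|_p$. In (iii), formulas involving derivatives are meant to hold almost everywhere. For $\gamma\in X$, define $D_n(\gamma)\in Y$ by
\begin{equation}\label{dyson}
D_0(\gamma):=1,\qquad D_n(\gamma)(t):=\int_0^tD_{n-1}(\gamma)(s)\,\gamma(s)\,ds.
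\end{equation}
These integrals exist; in (i), this is because the integrands are Lipschitz.
\end{numba}

\begin{la}\label{picard}
In each situation of\/ {\rm\ref{cases}} and for each $\gamma\in X$, the series $\Phi(\gamma):=\sum_{n\geq0}D_n(\gamma)$ converges in $Y$, and its sum solves {\rm(\ref{ivp})}. The map $\Phi\colon X\to Y$ is $\K$-analytic.
\end{la}
\begin{proof}
Let $\K=\C$ first. Define $n$-linear maps $\tau_n\colon X^n\to Y$ by $\tau_0:=1$ and
\[
\tau_n(\gamma_1,\ldots,\gamma_n)(t):=\int_0^t\tau_{n-1}(\gamma_1,\ldots,\gamma_{n-1})(s)\,\gamma_n(s)\,ds,
\]
so that $D_n(\gamma)=\tau_n(\gamma,\ldots,\gamma)$. Given $p\in P(A)$, take $q$ as in Lemma~\ref{boot} with $j=1$. For $n\geq1$, writing the derivative as an iterated integral gives
\[
p\big(\tau_n(\gamma_1,\ldots,\gamma_n)'(t)\big)\leq\Lambda(n)^n\,q(\gamma_n(t))\!\!\int\limits_{0\leq t_1\leq\cdots\leq t_{n-1}\leq t}\;\prod_{i=1}^{n-1}q(\gamma_i(t_i))\,dt_1\cdots dt_{n-1}.
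\]
The integral (read as $1$ if $n=1$) is at most $\prod_{i<n}\|\gamma_i\|_q$, so $\tau_n$ is continuous. If all $\gamma_i$ equal $\gamma$, it is at most $\|\gamma\|_q^{n-1}/(n-1)!$, by symmetry. Thus
\[
|D_n(\gamma)|_p\leq\frac{\Lambda(n)^n}{(n-1)!}\,\|\gamma\|_q^n.
\]
Since $\Lambda(n)/n\to0$, the series $\sum_n\Lambda(n)^n\rho^n/(n-1)!$ converges for every $\rho>0$. Hence $\sum_nD_n(\gamma)$ converges absolutely in the completion of $Y$, and the convergence with respect to $|.|_p$ is uniform on each set $\{\|\gamma\|_q<\rho\}$. As $p$ was arbitrary, the sum depends continuously on $\gamma$. By Lemma~\ref{quoted}\,(a), $\Phi$ is a complex analytic map into $Y$. Summing the identities $D_n(\gamma)'=D_{n-1}(\gamma)\gamma$ shows that $\Phi(\gamma)$ solves (\ref{ivp}).

If $\K=\R$, then $A_\C$ satisfies ($\dagger$) by (\ref{cplx}), and the spaces attached to it in \ref{cases} are $X_\C$ and $Y_\C$. The complex analytic map $\Phi\colon X_\C\to Y_\C$ takes $X$ into the closed real subspace $Y$, because each $D_n$ does. Its restriction has the asserted properties.
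\end{proof}

\section{Proof of Theorem I}\label{secthree}
We begin with the sufficiency of ($\dagger$), which we prove in a stronger form. The terminology is that of \cite{GN} and \cite{Meas}.

\begin{defn}
Let $k\in\N_0$. The group $A^\times$ is \emph{strongly $C^k$-regular} if $\evol$ is defined and smooth on all of $C^k([0,1],A)$. It is \emph{$C^k$-regular} if $\evol$ is defined on all of $C^\infty([0,1],A)$ and is smooth for the $C^k$-topology on this space. If $A$ is a Fr\'echet space, then $A^\times$ is \emph{$L^1$-regular} if (\ref{ivp}) has an absolutely continuous $A^\times$-valued solution $\Evol(\gamma)$ for each $\gamma\in L^1([0,1],A)$, and $\Evol\colon L^1([0,1],A)\to AC([0,1],A)$ is smooth. Each of these properties implies regularity.
\end{defn}

\begin{prop}\label{stronger}
Let $A$ be a continuous inverse algebra satisfying $(\dagger)$. In each situation of\/ {\rm\ref{cases}}, every $\gamma\in X$ has an evolution in $A^\times$, and $\Evol\colon X\to Y$ is $\K$-analytic. In particular:
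\begin{itemize}
\item[\rm(i)] If $A$ is Mackey-complete, then $A^\times$ is $C^0$-regular and strongly $C^1$-regular.
\item[\rm(ii)] If $A$ is sequentially complete, then $A^\times$ is strongly $C^0$-regular.
\item[\rm(iii)] If $A$ is a Fr\'echet space, then $A^\times$ is $L^1$-regular.
\end{itemize}
\end{prop}
\begin{proof}
In view of Lemma~\ref{picard}, we have to show that $\eta:=\Phi(\gamma)$ has invertible values. The opposite algebra also satisfies ($\dagger$). Applying the lemma to it and to $-\gamma$, we get $\zeta\in Y$ with $\zeta'=-\gamma\zeta$ and $\zeta(0)=1$. Then $(\eta\zeta)'=0$, so $\eta\zeta=1$. Consequently, $\zeta\eta$ is a continuous curve of idempotents. As $1$ is the only invertible idempotent,
\[
\{t\colon\zeta(t)\eta(t)=1\}=\{t\colon\zeta(t)\eta(t)\in A^\times\}.
\]
This set is closed and open in $[0,1]$ and contains $0$. Hence $\zeta\eta=1$, and $\Evol=\Phi$. The remaining assertions follow because evaluation at $1$ is continuous and linear on $Y$, and $C^1$-curves are Lipschitz.
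\end{proof}

The next two lemmas need no completeness.

\begin{la}\label{nec}
Let $A$ be a continuous inverse algebra. If $\evol\colon\cD\to A^\times$ is continuous at $0$, then $A$ satisfies $(\dagger)$.
\end{la}
\begin{proof}
Let $p\in P(A)$. There are $k\in\N_0$ and $u\in P(A)$ such that
\begin{equation}\label{cont}
p(\evol(\gamma)-1)\leq1\quad\mbox{for all $\gamma\in\cD$ with $\|\gamma\|_{C^k,u}\leq1$.}
\end{equation}
Choose $v\in P(A)$ with $u(xy)\leq v(x)v(y)$ for all $x,y\in A$, and a balanced open $0$-neighbourhood $V$ with $1+V\sub A^\times$. Let $h\colon\R\to[0,1]$ be smooth, with $h(t)=0$ for $t\leq1/3$ and $h(t)=1$ for $t\geq2/3$. The map
\[
f\colon\R\times V\to A,\qquad f(t,y):=h'(t)\,(1+h(t)y)^{-1}
\]
is smooth. As $[0,1]$ is compact, there are $C>0$ and a $0$-neighbourhood $W\sub V$ such that $v(\partial_t^jf(t,y))\leq C$ for all $j\leq k$, $t\in[0,1]$ and $y\in W$. Choose $q\in P(A)$ with $q\geq Cv$ and $\{q\leq1\}\sub W$.

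Now let $n\in\N$ and $y_1,\ldots,y_n\in A$ with $q(y_i)\leq n^{-k-1}$. The smooth curve
\[
\eta(t):=(1+h(nt)y_1)\,(1+h(nt-1)y_2)\cdots(1+h(nt-n+1)y_n)
\]
in $A^\times$ starts at $1$, so it is the evolution of $\gamma:=\eta^{-1}\eta'\in\cD$. On $[\frac{i-1}n,\frac in]$, the first $i-1$ factors of $\eta$ are constant and the last $n-i$ factors equal $1$. On this interval we therefore have $\gamma(t)=nf(nt-i+1,y_i)\,y_i$, and
\[
u(\gamma^{(j)}(t))\leq n^{j+1}Cv(y_i)\leq n^{k+1}q(y_i)\leq1\quad\mbox{for $j\leq k$.}
\]
By (\ref{cont}), $p\big((1+y_1)\cdots(1+y_n)-1\big)\leq1$. The same holds after any change of the signs of the $y_i$. Since
\[
y_1\cdots y_n=2^{-n}\sum_{\ve\in\{-1,1\}^n}\ve_1\cdots\ve_n\big((1+\ve_1y_1)\cdots(1+\ve_ny_n)-1\big),
\]
we conclude that $p(y_1\cdots y_n)\leq1$. Thus $\|\mu_n\|_{p,q}\leq n^{(k+1)n}$.
\end{proof}

\begin{la}\label{comm}
For a continuous inverse algebra, $(\dagger)$ is equivalent to condition {\rm(b)} of Theorem~{\rm I}.
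\end{la}
\begin{proof}
Since $\|\kappa_n\|_{p,q}\leq2^{n-1}\|\mu_n\|_{p,q}$, condition ($\dagger$) implies (b). Conversely, assume (b) and let $p\in P(A)$. Take $u$ as in Lemma~\ref{sym}, and then $q$ and $s$ with $\|\kappa_k\|_{u,q}\leq k^{sk}$ for all $k$. If $q(x_1),\ldots,q(x_n)\leq1$, the elements $z_B$ of Lemma~\ref{pbw} satisfy $u(z_B)\leq n^{(s+1)|B|}$. For each partition $\{B_1,\ldots,B_m\}$ of $\{1,\ldots,n\}$, we obtain
\[
p\big(\mu_m^{\sym}(z_{B_1},\ldots,z_{B_m})\big)\leq u(z_{B_1})\cdots u(z_{B_m})\leq n^{(s+1)n}.
\]
There are at most $n^n$ partitions, so $\|\mu_n\|_{p,q}\leq n^{(s+2)n}$.
\end{proof}

\begin{proof}[Proof of Theorem I]
If $A$ is Mackey-complete and satisfies ($\dagger$), then $A^\times$ is regular by Proposition~\ref{stronger}. If $A^\times$ is regular, then $A$ is Mackey-complete by \cite[Proposition~6.3.2]{Book} and satisfies ($\dagger$) by Lemma~\ref{nec}.

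Condition (a) gives $\|\mu_n\|_{p,q}\leq Cr^{-n}n^n$ for some $C$, and hence ($\dagger$). The converse follows from Lemma~\ref{boot} with $j=1$. Condition (b) was treated in Lemma~\ref{comm}, and (c) implies ($\dagger$) by Lemma~\ref{nec}.

To deduce (c) from ($\dagger$), note that the completion $\widetilde A$ is a locally convex algebra with continuous multiplication which satisfies ($\dagger$). As in the proof of Proposition~\ref{stronger}, Lemma~\ref{picard} provides for each $\gamma\in\cD$ curves $\Phi(\gamma)$ and $\zeta$ in $\widetilde A$ with $\zeta'=-\gamma\zeta$, $\zeta(0)=1$ and $\Phi(\gamma)\zeta=1$. The same differentiation gives $\Evol(\gamma)\zeta=1$. Since $\Evol(\gamma)$ has invertible values, $\zeta=\Evol(\gamma)^{-1}$, and thus $\Phi(\gamma)=\Evol(\gamma)$. Now (c) follows from the continuity of~$\Phi$.
\end{proof}

\section{Proof of Theorem II}\label{secfour}
We construct one graded algebra $R$ and complete it with respect to various systems of weights. The weights make long words in the generators large, while the relations keep powers small.

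\begin{numba}\label{relations}
Let $M$ be a finite non-empty multiset of non-empty words in $a,b$. Sums and products over $w\in M$ are taken with multiplicities. The \emph{degree} of $M$ is $n:=\sum_{w\in M}|w|$. Let
\[
S_M:=\sum w_1\cdots w_m\in F_n,
\]
where the sum runs over the distinct sequences $(w_1,\ldots,w_m)$ with underlying multiset $M$. The number of these sequences is denoted by $\nu_M$. We call $w\in M$ \emph{long} if $|w|\geq\Lambda(n)$, and \emph{short} otherwise. We call $M$ \emph{fine} if the lengths of its long members add up to at most $n/2$.
\end{numba}

\begin{la}\label{count}
The number $r_n$ of fine multisets of degree $n$ is at most $2^{n/2}e^{o(n)}$.
\end{la}
\begin{proof}
There are at most $2^{\Lambda(n)+1}=4n^{\log2}$ words of length less than $\Lambda(n)$, and each occurs in $M$ at most $n$ times. As $\log2<1$, the number of possibilities for the short part of $M$ is at most $(n+1)^{4n^{\log2}}=e^{o(n)}$.

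Concatenate the long members of $M$ in some order. The result is a word of length at most $n/2$, and there are at most $2^{n/2+1}$ such words. The long part of $M$ is determined by this word together with the set of positions at which its members end. The latter is a subset of $\{1,\ldots,n\}$ with at most $\delta n$ elements, where $\delta:=1/\Lambda(n)\leq1$. The number of such subsets is
\[
\sum_{j\leq\delta n}\binom nj\leq\delta^{-\delta n}(1+\delta)^n\leq(e/\delta)^{\delta n}=e^{o(n)},
\]
since $\delta\to0$ as $n\to\infty$. Multiplying the three bounds proves the lemma.
\end{proof}

\begin{numba}\label{golod}
Since $\frac23\sqrt2<1$, we can fix $N\geq4$ with $\sum_{n\geq N}r_n(2/3)^n\leq1/3$. Let $I\sub F$ be the ideal generated by the $S_M$ for all fine $M$ of degree at least $N$. Put
\[
R:=F/I=\bigoplus_{n\geq0}R_n,
\]
and let $\pi\colon F\to R$ be the quotient map. Then $R_0=\K$, $\dim R_1=2$, and $R_n\neq\{0\}$ for all $n$ by Lemma~\ref{gs}. We give $F_n$ the $\ell^1$-norm with respect to the basis of words, and $R_n$ the quotient norm $\|.\|$. Then $\|xy\|\leq\|x\|\,\|y\|$ for homogeneous $x,y\in R$.

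Let $c\leq1$ be the maximum of $\|\pi(w)\|$ over the words of length $n$. The definition of the quotient norm gives $\|x\|\leq c\|x\|$ for all $x\in R_n$, so $c=1$. Thus, for each $n\in\N$, there are
\begin{equation}\label{word}
z_1,\ldots,z_n\in\{\pi(a),\pi(b)\}\quad\mbox{with}\quad\|z_1\cdots z_n\|=1.
\end{equation}
\end{numba}

\begin{defn}
A sequence $g=(g_k)_{k\in\N}$ of unbounded, non-decreasing functions $g_k\colon[1,\infty[\,\to[1,\infty[$ is \emph{admissible} if
\begin{equation}\label{adm}
g_{k+1}(\Lambda(t))\geq2g_k(t)\quad\mbox{for all $k\in\N$ and $t\geq1$.}
\end{equation}
In this case we put $\omega_k(0):=1$ and $\omega_k(n):=e^{ng_k(n)}$ for $n\in\N$, and define
\[
A_g:=\Big\{x=(x_n)\in\prod_{n\geq0}R_n\colon\;p_k(x):=\sum_{n\geq0}\omega_k(n)\|x_n\|<\infty\mbox{ for all $k\in\N$}\Big\}.
\]
\end{defn}

\begin{prop}\label{cia}
For each admissible $g$, the norms $p_k$ and the Cauchy product make $A_g$ a nuclear Fr\'echet continuous inverse algebra, with unit group $\{x\in A_g\colon x_0\neq0\}$. It does not satisfy $(*)$.
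\end{prop}
\begin{proof}
From (\ref{adm}) and $\Lambda(t)\leq t$ we get $g_{k+1}\geq2g_k$, and hence
\begin{equation}\label{ratio}
\omega_k(n)\leq e^{-ng_1(n)}\,\omega_{k+1}(n)\quad\mbox{for all $k,n\in\N$.}
\end{equation}
Put $C_k:=\omega_k(N)$.

\emph{Nuclearity.} The space $A_g$ is the projective limit of the Banach spaces $E_k:=\{x\in\prod_nR_n\colon p_k(x)<\infty\}$, so it is a Fr\'echet space. By Auerbach's lemma, the identity map of $R_n$ has nuclear norm at most $\dim R_n\leq2^n$. By (\ref{ratio}), the inclusion $E_{k+1}\to E_k$ is therefore nuclear, of nuclear norm at most $\sum_n2^ne^{-n}$. Hence $A_g$ is nuclear.

\emph{Multiplication.} We claim that $\omega_k(i+j)\leq C_k\,\omega_{k+1}(i)\,\omega_{k+1}(j)$ for all $i\geq j\geq0$. If $i\leq2$, this holds because $i+j\leq N$. If $i\geq3$, then $\Lambda(2i)\leq i$, and (\ref{adm}) gives
\[
(i+j)\,g_k(i+j)\leq2i\,g_k(2i)\leq i\,g_{k+1}(\Lambda(2i))\leq i\,g_{k+1}(i).
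\]
The claim follows, and with it $p_k(xy)\leq C_k\,p_{k+1}(x)\,p_{k+1}(y)$. So $A_g$ is an algebra with continuous multiplication.

\emph{Powers.} Let $M$ be a multiset of degree $n$ with $\pi(S_M)\neq0$. Then $n<N$, or $M$ is not fine. In the second case, the long members alone contribute enough to give
\[
\sum_{w\in M}|w|\,g_{k+1}(|w|)\geq\frac n2\,g_{k+1}(\Lambda(n))\geq n\,g_k(n).
\]
In both cases,
\begin{equation}\label{key}
\omega_k(n)\leq C_k\prod_{w\in M}\omega_{k+1}(|w|).
\end{equation}
Let $x$ belong to the closed ideal $J:=\{x\in A_g\colon x_0=0\}$. As $F_n$ is finite-dimensional, there are scalars $c_w$ with $x_n=\sum_{|w|=n}c_w\pi(w)$ and $\|x_n\|=\sum_{|w|=n}|c_w|$ for all $n\in\N$. For $m\in\N$, the component of $x^m$ of degree $n$ is
\[
\sum_M\Big(\prod_{w\in M}c_w\Big)\pi(S_M),
\]
where $M$ runs through the multisets of degree $n$ with $m$ members. Using (\ref{key}) and $\|\pi(S_M)\|\leq\nu_M$, and summing now over all $M$ with $m$ members, we get
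\begin{eqnarray*}
p_k(x^m)&\leq&C_k\sum_M\nu_M\prod_{w\in M}|c_w|\,\omega_{k+1}(|w|)\\
&=&C_k\Big(\sum_w|c_w|\,\omega_{k+1}(|w|)\Big)^m\;=\;C_k\,p_{k+1}(x)^m.
\end{eqnarray*}
The components of $x^m$ of degree less than $m$ vanish. Hence (\ref{ratio}) improves this estimate to
\begin{equation}\label{power}
p_k(x^m)\leq e^{-mg_1(m)}p_{k+1}(x^m)\leq C_{k+1}\big(e^{-g_1(m)}p_{k+2}(x)\big)^m.
\end{equation}

\emph{Inversion.} Since $g_1(m)\to\infty$, (\ref{power}) shows that $\sum_{m\geq0}x^m$ converges absolutely in $A_g$ for every $x\in J$. The convergence with respect to $p_k$ is uniform on each $p_{k+2}$-ball in $J$. Thus $1-x$ is invertible, and $x\mapsto(1-x)^{-1}$ is continuous on $J$. An element $y\in A_g$ with $y_0\neq0$ equals $y_0(1-x)$ with $x:=1-y/y_0\in J$, while no element of $J$ is invertible. So $A_g^\times=A_g\setminus J$ is open and inversion is continuous.

\emph{Failure of $(*)$.} Given $q\in P(A_g)$, let $c:=\max\{1,q(\pi(a)),q(\pi(b))\}$. By (\ref{word}), we have $\|\mu_n\|_{p_1,q}\geq(e^{g_1(n)}/c)^n$. Hence $\sum_nr^n\|\mu_n\|_{p_1,q}=\infty$ for every $r>0$.
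\end{proof}

Slowly growing weights now give a regular unit group, and rapidly growing weights a non-regular one.\medskip

\begin{proof}[Proof of Theorem II\,(a)]
Since $\Lambda(t)\leq t-\frac14$ for $t\geq2$, the number
\[
\lambda(t):=1+\min\{j\in\N_0\colon\Lambda_j(t)\leq2\}
\]
is defined for all $t\geq1$, and $\lambda(t)\leq4t$. The function $\lambda$ is non-decreasing and unbounded, and $\lambda(t)\leq\lambda(\Lambda(t))+1\leq2\lambda(\Lambda(t))$. Therefore $g_k:=4^k\lambda$ defines an admissible sequence, and
\[
g_k(t)\leq4^{k+1}\lambda(\Lambda_2(t))\leq4^{k+2}\Lambda_2(t).
\]
By Proposition~\ref{cia} and Theorem~I, it suffices to verify ($\dagger$) for $A_g$.

Fix $k$, and choose $N_k\in\N$ such that $2\Lambda_2(n)\leq\sqrt n$ and $4^{k+3}\Lambda_2(n)^2\leq\log n$ for all $n\geq N_k$. We claim that
\begin{equation}\label{mm}
\omega_k(n)\leq\omega_k(N_k)\,m^m\,\omega_{k+2}(n_1)\cdots\omega_{k+2}(n_m)
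\end{equation}
whenever $n=n_1+\cdots+n_m$ with $n_i\in\N_0$. We may assume that $n\geq N_k$. If the $n_i$ with $n_i\geq\Lambda_2(n)$ add up to at least $n/2$, then two applications of (\ref{adm}) give
\[
\sum_{i=1}^m\log\omega_{k+2}(n_i)\geq\frac n2\,g_{k+2}(\Lambda_2(n))\geq n\,g_k(n).
\]
Otherwise the remaining $n_i$ add up to more than $n/2$. Then $m\geq n/(2\Lambda_2(n))\geq\sqrt n$, and
\[
m\log m\geq\frac{n\log n}{4\Lambda_2(n)}\geq4^{k+2}\,n\,\Lambda_2(n)\geq n\,g_k(n).
\]
This proves (\ref{mm}). Expanding a product of $m$ elements into homogeneous components, we deduce that $\|\mu_m\|_{p_k,p_{k+2}}\leq\omega_k(N_k)\,m^m$ for all $m\in\N$. So ($\dagger$) holds, with $s=1$.
\end{proof}

\begin{rem}\label{notAE}
For this algebra $A_g$, the group $\GL_2(A_g)$ is regular by the corollary in the introduction. In terms of matrix units, we have
\[
\kappa_n(x_1e_{11},\ldots,x_{n-1}e_{11},x_ne_{12})=x_1\cdots x_n\,e_{12}.
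\]
As $A_g$ violates ($*$), the Lie algebra of $\GL_2(A_g)$ is not asymptotic estimate.
\end{rem}

\begin{proof}[Proof of Theorem II\,(b)]
We choose the curve first and the weights afterwards. For $\gamma\in C([0,1],R_1)$, the recursion (\ref{dyson}) defines curves $D_n(\gamma)$ in the finite-dimensional spaces $R_n$. For $n\in\N$, the map
\[
Q_n\colon C([0,1],R_1)\to R_n,\qquad\gamma\mapsto D_n(\gamma)(1)
\]
is a continuous homogeneous polynomial. To see that $Q_n\neq0$, take $z_1,\ldots,z_n$ as in (\ref{word}) and continuous real functions $\varphi_i$ with integral $1$ and support in $[\frac{i-1}n,\frac in]$. The coefficient of $s_1\cdots s_n$ in $Q_n(\sum_is_i\varphi_iz_i)$ is then $z_1\cdots z_n\neq0$.

Let $E$ be the Fr\'echet space of everywhere convergent power series $\sum_jt^jv_j$ with $v_j\in R_1$, with the norms $\sum_j\rho^j\|v_j\|$ for $\rho\in\N$. The restriction map $E\to C([0,1],R_1)$ is continuous, and its image is dense by the Weierstrass approximation theorem. Hence $Q_n$ is a non-zero continuous polynomial on $E$, and its zero set is closed and nowhere dense. By Baire's theorem, there is $\gamma\in E$ with $Q_n(\gamma)\neq0$ for all $n\in\N$.

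Each $D_n(\gamma)$ is now a non-zero analytic function of $t$. So there are $t_n\in\,]0,1/n]$ with $D_n(\gamma)(t_n)\neq0$. Choose an unbounded, non-decreasing function $g_1\colon[1,\infty[\,\to[1,\infty[$ such that
\[
e^{ng_1(n)}\,\|D_n(\gamma)(t_n)\|\geq n\quad\mbox{for all $n\in\N$,}
\]
and put $g_{k+1}(t):=2g_k(e^{t-1})$. Then $g$ is admissible, and $A:=A_g$ is a nuclear Fr\'echet continuous inverse algebra by Proposition~\ref{cia}.

Suppose that $\eta\colon[0,\ve]\to A$ is a $C^1$-solution of (\ref{ivp}), where $0<\ve\leq1$. Its homogeneous components satisfy $\eta_0=1$, as well as $\eta_n'=\eta_{n-1}\gamma$ and $\eta_n(0)=0$ for $n\geq1$. Thus $\eta_n=D_n(\gamma)$ on $[0,\ve]$. It follows that $p_1(\eta(t_n))\geq n$ for all $n\geq1/\ve$, which contradicts the continuity of $\eta$ at~$0$.
\end{proof}

\begin{proof}[Proof of Theorem II\,(c)]
We apply the suspension of Han and Saluta \cite[Theorem~1.2]{HS} to $A$ and $\gamma$ from (b). The algebra
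\[
\cB:=C^\infty(\R/\Z,A)\cong C^\infty(\R/\Z,\K)\,\widehat\otimes\,A
\]
is a nuclear Fr\'echet space and a continuous inverse algebra (cf.\ \cite{ALG}). The translations $\alpha_t(f):=f(\,\cdot+t)$ form a smooth action of $\R$ on $\cB$ by algebra automorphisms. So $G:=\cB^\times\rtimes_\alpha\R$ is a Lie group modelled on the nuclear Fr\'echet space $\cB\times\R$.

Choose $\xi\in\cB$ with $\xi(t)=\gamma(t)$ for $t\in[0,\frac12]$. A smooth one-parameter subgroup of $G$ with initial velocity $(\xi,1)$ would have the form $t\mapsto(f_t,t)$, where $f_0=1$ and $f_{t+s}=f_t\,\alpha_t(f_s)$. Differentiation at $s=0$ gives $\frac d{dt}f_t=f_t\,\alpha_t(\xi)$. Then $\eta(t):=f_t(0)$ solves (\ref{ivp}) on $[0,\frac12]$, contrary to (b).
\end{proof}

\appendix
\section{Proofs of the lemmas in Section~\ref{secone}}

\begin{proof}[Proof of Lemma~\ref{sym}]
We may assume that $\K=\C$, because the complexification of a real continuous inverse algebra is again one \cite[Proposition~3.4]{ALG}. Choose $v\in P(A)$ such that $1-x\in A^\times$ and $p((1-x)^{-1}-1)\leq1$ whenever $v(x)\leq2$. If $v(x)\leq1$, then $z\mapsto(1-zx)^{-1}-1$ is holomorphic for $|z|<2$, and its $m$-th Taylor coefficient at $0$ is $x^m$ for $m\geq1$. Cauchy's estimates yield $p(x^m)\leq1$. The polarization identity
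\[
\mu_m^{\sym}(x_1,\ldots,x_m)=\frac1{2^mm!}\sum_{\ve\in\{-1,1\}^m}\ve_1\cdots\ve_m\,(\ve_1x_1+\cdots+\ve_mx_m)^m
\]
now gives $\|\mu_m^{\sym}\|_{p,v}\leq m^m/m!\leq e^m$. Take $u:=ev$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{pbw}]
Consider the formal power series $Z:=\log(e^{X_1}\cdots e^{X_n})$ in non-commuting variables. Let $Z_B$ be its component of degree $1$ in each $X_i$ with $i\in B$ and of degree $0$ in the other variables. Write $X_B$ for the product of the $X_i$ with $i\in B$, in increasing order. The logarithmic series gives
\[
Z_B=\sum_{(B_1,\ldots,B_j)}\frac{(-1)^{j-1}}j\,X_{B_1}\cdots X_{B_j},
\]
summed over the ordered partitions of $B$. If $|B|=k$, there are at most $k^k$ of these. By the Baker--Campbell--Hausdorff theorem, $Z_B$ is a Lie polynomial. By the Dynkin--Specht--Wever theorem, it is therefore unchanged when each monomial $X_{i_1}\cdots X_{i_k}$ is replaced with $\frac1k\kappa_k(X_{i_1},\ldots,X_{i_k})$ (see \cite{Reu} for both theorems). So $z_B:=Z_B(x_1,\ldots,x_n)$ has the required form.

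In the identity $e^{X_1}\cdots e^{X_n}=e^Z$, compare the components of degree $1$ in every variable. This yields
\[
X_1\cdots X_n=\sum_{(B_1,\ldots,B_m)}\frac1{m!}\,Z_{B_1}\cdots Z_{B_m},
\]
summed over the ordered partitions of $\{1,\ldots,n\}$. It remains to collect the $m!$ orderings of each partition and to substitute $x_i$ for $X_i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{gs}]
Let $I_n:=I\cap F_n$ and $d_n:=\dim F_n/I_n$, and let $V_j$ be the span of the given generators of degree $j$. For $n\geq1$, we have
\[
I_n=I_{n-1}F_1+\sum_{j=2}^nF_{n-j}V_j,\qquad I_{n-j}V_j\sub I_{n-1}F_1,
\]
and $\dim F_n/(I_{n-1}F_1)=2d_{n-1}$. Hence $d_n\geq2d_{n-1}-\sum_{j=2}^nr_jd_{n-j}$. We show by induction that $d_n\geq\frac32d_{n-1}$ for all $n\geq1$. If this holds for all smaller indices, then $d_{n-j}\leq(2/3)^{j-1}d_{n-1}$ for $2\leq j\leq n$, and so
\[
d_n\geq\Big(2-\frac32\sum_{j\geq2}r_j(2/3)^j\Big)d_{n-1}\geq\frac32\,d_{n-1}.
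\]
Since $d_0=1$, all $d_n$ are positive.
\end{proof}

\end{document}
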